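# Sinai localization replaces Anderson localization in open quantum chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle on $\mathbb Z$ governed by a Lindblad equation with local terms and independent disorder. Such systems are commonly expected to be diffusive. We prove that this fails for the Anderson model with coherence-creating dissipation, at every strength of disorder and dissipation, and with or without additional dephasing. The particle travels only a distance of order $(\log t)^2$, its position distribution keeps a width of order one, and the steady state of a long chain is concentrated around a single site. The proof rests on a criterion: localization occurs as soon as one periodic configuration of the disorder carries a steady current. For general reflection-symmetric local Lindbladians with dephasing the criterion is sharp. If it fails, the motion is diffusive, and this alternative is destroyed by arbitrarily small perturbations.

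## 1. Introduction

An environment destroys the interference behind Anderson localization, and the particle is then expected to diffuse. This is a theorem for certain translation-covariant forms of noise [FS]. Klausen and Warzel [KW] studied Lindblad equations with local terms and showed that strong disorder leaves a trace in the exponential decay of the off-diagonal matrix elements. Their main disordered example is the Anderson model with the coherence-creating dissipation of [Di]. For the diagonal matrix elements, they record the general belief that this model is diffusive as well. Simulations in one dimension have shown steady states with a few bright spots [YLDI] and diffusing quantum trajectories [YLI].

We determine the long-time behaviour of the diagonal in one dimension, and find that the belief is false there. At time $t$ the particle sits within a bounded distance of a site determined by the disorder, and this site is at distance of order $(\log t)^2$ from the origin. The steady state of a long chain is localized in the same way (Theorems 2.5 and 5.1). No parameter needs to be small or large.

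Neither the law of the disorder nor the dissipation distinguishes left from right. Together with coherent hopping, however, they turn a typical stretch of the potential into a small ratchet. The pushes of different stretches add up like a random walk, and the particle is trapped near a minimum of the resulting effective potential. Our main technical result reduces this scenario to the existence of a single periodic configuration with non-zero current.

We present two applications. The first is the Anderson model just described. The second is a classification of reflection-symmetric local Lindbladians with dephasing and non-vanishing hopping: each of them is either localized or diffusive, and periodic configurations decide which (Theorem 5.2).

For classical nearest-neighbour walks, this form of localization is due to Sinai [Si], Golosov [Go] and Kesten [Ke]. Bolthausen and Goldsheid [BG] used products of random matrices to extend Sinai's theorem to strips and bounded jumps with independent transition probabilities. The exceptional diffusive regime on strips is studied in [BG, DG]. Longhi [Lo] observed Sinai transport in a Lindblad chain with randomly asymmetric incoherent hopping rates, by a mapping to the classical walk. In the Anderson model above, the dissipation is the same on every bond. The walk that we extract from it has unbounded jumps, and each transition probability depends on the whole potential. We replace transfer matrices by an estimate on how finite-volume invariant measures react to cutting the chain.

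Section 2 contains the setting and the criterion, which is proved in Sections 3 and 4. Section 5 gives the applications. The appendices contain absorption estimates and elementary facts on Markov chains.

## 2. Random local Lindbladians and their quantum jumps

Let $S$ be a compact metric space and $\nu$ a probability measure with support $S$. The disorder $\omega\in\Omega=S^{\mathbb Z}$ has law $\mathbb P=\nu^{\otimes\mathbb Z}$, and $\tau$ denotes the shift. On $\ell^2(\mathbb Z)$ we write $\rho(x,y)=\langle\delta_x,\rho\delta_y\rangle$, and $X$ is the position operator. For integers $x,y$, the set $[x,y]$ consists of the integers between them, in either order. Constants $c,C>0$ may change from line to line. They never depend on $\omega$ or on the volume.

**Assumption 2.1 (Random local Lindbladian).** We have $\mathcal L=\sum_Z\mathcal L_Z$, where $Z$ runs over intervals of diameter at most $R$ and
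$$\mathcal L_Z(\rho)=-i[h_Z,\rho]+\sum_\alpha\Big(L_{Z,\alpha}\rho L_{Z,\alpha}^*-\tfrac12\{L_{Z,\alpha}^*L_{Z,\alpha},\rho\}\Big).$$
The operator $h_Z=h_Z^*$ and the finitely many jump operators $L_{Z,\alpha}$ are supported in $Z$ and are continuous functions of $\omega_Z$. The family $(\mathcal L_Z)$ is covariant under shifts and under the reflection $x\mapsto-x$.

For an interval $\Lambda$, finite or not, put
$$\mathcal L_\Lambda=\sum_{Z\subset\Lambda}\mathcal L_Z,\qquad K_\Lambda=\sum_{Z\subset\Lambda}\Big(-ih_Z-\tfrac12\sum_\alpha L_{Z,\alpha}^*L_{Z,\alpha}\Big).$$
We omit the subscript when $\Lambda=\mathbb Z$, and write $\rho_t=e^{t\mathcal L}(\rho)$. For a multiplication operator $F$,
$$\mathcal L_Z^*(F)\text{ is supported in }Z,\qquad \|\mathcal L_Z^*(F)\|\le C\operatorname{osc}_ZF.\tag{2.1}$$

### 2.1. Examples: coherence creation and dephasing

**Example 2.2.** Let $S\subset\mathbb R$ and $H=-J\Delta+V$, where $\Delta$ is the graph Laplacian and $V\delta_x=\omega_x\delta_x$. The jump operators are
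$$\sqrt\gamma\,|\delta_x+\delta_{x+1}\rangle\langle\delta_x-\delta_{x+1}|\qquad\text{and}\qquad\sqrt{\gamma_0}\,|\delta_x\rangle\langle\delta_x|,\qquad x\in\mathbb Z,$$
with $\gamma>0$ and $\gamma_0\ge0$. Thus $K=-iV+(\gamma+iJ)\Delta-\gamma_0/2$. The case $\gamma_0=0$ is the model of [KW, YLDI].

We treat two classes of Lindbladians. In each, a family of rank-one jump operators $|\varphi_x\rangle\langle\psi_x|$, $x\in\Lambda^\circ$, is singled out.

**(C)** Example 2.2 with $\gamma_0=0$ and $|S|\ge2$. Here $\varphi_x=(\delta_x+\delta_{x+1})/\sqrt2$ and $\psi_x=\sqrt{2\gamma}(\delta_x-\delta_{x+1})$. The set $\Lambda^\circ$ is $\Lambda$ without its right endpoint.

**(D)** Any Lindbladian as in Assumption 2.1 that contains the on-site jump operators $\sqrt{\gamma_0}|\delta_x\rangle\langle\delta_x|$ with $\gamma_0>0$, and satisfies $|K_\Lambda(x,y)|\ge c$ for all $\omega$, all $\Lambda$ and all neighbours $x,y\in\Lambda$. Here $\varphi_x=\delta_x$, $\psi_x=\sqrt{\gamma_0}\delta_x$ and $\Lambda^\circ=\Lambda$.

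Example 2.2 with $\gamma_0>0$ belongs to class (D).

### 2.2. The jump chain

Let $\Pi_x=|\varphi_x\rangle\langle\varphi_x|$ and
$$\mathcal L^0_\Lambda(\rho)=\mathcal L_\Lambda(\rho)-\sum_{x\in\Lambda^\circ}\langle\psi_x,\rho\psi_x\rangle\Pi_x .$$
The semigroup $e^{t\mathcal L^0_\Lambda}$ is positive and does not increase the trace. Define
$$G^\Lambda_x=\int_0^\infty e^{t\mathcal L^0_\Lambda}(\Pi_x)\,dt,\qquad g_\Lambda(x,y)=G^\Lambda_x(y,y),\qquad p_\Lambda(x,y)=\langle\psi_y,G_x^\Lambda\psi_y\rangle .$$
The last two are understood as integrals of non-negative functions. We have $\sum_yp_\Lambda(x,y)\le1$, with equality if $\operatorname{Tr}G_x^\Lambda<\infty$. In finite volume, any missing mass is added to the diagonal.

Iterating Duhamel's formula gives
$$\rho_t=e^{t\mathcal L^0}(\rho)+\sum_{k\ge0}\mathbf E\Big[1_{s_k\le t}\,e^{(t-s_k)\mathcal L^0}(\Pi_{Y_k})\Big].\tag{2.2}$$
Here $(Y_k,s_k)$ is the following process. From the state $\rho$, the first jump goes to $y$ at time $s$ with density $\langle\psi_y,e^{s\mathcal L^0}(\rho)\psi_y\rangle$. The process then restarts from $\Pi_y$. Thus $(Y_k)$ is a Markov chain with transition matrix $p$. Jumps occur at rate at most $C$, and the mean waiting time after a jump to $x$ is $\operatorname{Tr}G_x\geq c$.

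Since $e^{t\mathcal L^0_\Lambda}(\rho)\ge e^{tK_\Lambda}\rho e^{tK_\Lambda^*}$, a Taylor expansion at $t=0$ gives a constant $\kappa>0$ with
$$p_\Lambda(x,x\pm1)\ge\kappa\qquad\text{whenever }x,x\pm1\in\Lambda^\circ.$$
Moreover, $p_\Lambda(x,y)$ is *lower semicontinuous* in $(\omega,\Lambda)$, where the endpoints of $\Lambda$ range over $\mathbb Z\cup\{\pm\infty\}$. Indeed, the integrals up to a finite time are continuous.

In class (D) we call every site *good*. In class (C) we fix a small $\eta_0>0$ and call $z$ good if $|\omega_z-\omega_{z+1}|>\eta_0$. Let $N(x,y)$ be the number of good sites in $[x,y]$, and let $\ell_\Lambda(y)$ be the distance from $y$ to the nearest good site of $\Lambda^\circ$.

**Lemma 2.3 (Absorption).** There is $\mu>0$ such that for all $\omega$ and $\Lambda$,
$$\sum_{u:\,y\in[x,u]}p_\Lambda(x,u)\le Ce^{-\mu N(x,y)},\qquad g_\Lambda(x,y)\le C(1+\ell_\Lambda(y))\,e^{-\mu N(x,y)}.\tag{2.3}$$
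The same bounds hold if $\Pi_x$ is replaced by a state supported within a fixed distance of $x$. If $\ell_\Lambda$ is bounded, then $e^{t\mathcal L^0_\Lambda}$ decays exponentially on the trace class. Finally, for $\Lambda'\subset\Lambda$ and $x\in\Lambda'^\circ$,
$$\sum_{y\in\Lambda'^\circ\setminus\{x\}}|p_\Lambda(x,y)-p_{\Lambda'}(x,y)|\le C\Big(\operatorname{Tr}G_x^\Lambda\sum_{\operatorname{dist}(y,\Lambda\setminus\Lambda')\le R}g_\Lambda(x,y)\Big)^{1/2}.\tag{2.4}$$

The proof is in Appendix A. In particular, $p$ is almost surely stochastic.

### 2.3. Ratchets and the criterion for localization

Let $\varpi\in\Omega$ be periodic, and non-constant in class (C). For $\eta_0$ small it has good sites, so its chain has exponentially decaying jumps. Let $\pi$ be the periodic invariant measure of this chain, with mass one per period.

**Definition 2.4.** We call $\varpi$ a *ratchet* if its drift $v=\sum_{x\in\text{period}}\pi(x)\sum_yp(x,y)(y-x)$ is non-zero.

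This is a statement about currents. We have $\mathcal L(G_x)=-\Pi_x+\sum_yp(x,y)\Pi_y$. Hence the periodic positive matrix $\Theta=\sum_x\pi(x)G_x$ satisfies $\mathcal L(\Theta)=0$ entrywise, and
$$\sum_yp(x,y)(y-x)=\operatorname{Tr}\mathcal L^*(X)G_x,\qquad v=\sum_{z\in\text{period}}\operatorname{Tr}\mathcal L^*(1_{X>z})\Theta.\tag{2.5}$$
The terms of the last sum are the currents of $\Theta$ through the bonds $(z,z+1)$. By stationarity they are all equal.

**Theorem 2.5 (Criterion for localization).** Let $\mathcal L$ be of class (C) or (D) and suppose that it has a ratchet. Then there is $\sigma>0$ such that the following hold for every finitely supported initial state $\rho$.

1. For every $q>0$ and all large $t$,
$$c(\log t)^{2q}\le\mathbb E\operatorname{Tr}|X|^q\rho_t\le C(\log t)^{2q}.$$
Almost surely, $\operatorname{Tr}|X|^q\rho_t=o\big((\log t)^{2q}(\log\log t)^2\big)$.

2. Let $b_t(\omega)$ be the smallest median of the distribution $\rho_t(x,x)$. Then
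$$\lim_{r\to\infty}\limsup_{t\to\infty}\mathbb E\sum_{|x-b_t|>r}\rho_t(x,x)=0.$$
Moreover, $\sigma^2b_t/(\log t)^2$ converges in law to Kesten's distribution, whose density is
$$\frac2\pi\sum_{k\ge0}\frac{(-1)^k}{2k+1}e^{-(2k+1)^2\pi^2|x|/8}.$$

3. With probability tending to one, $\mathcal L_{[1,n]}$ has a unique steady state $\rho^{(n)}$. There are random sites $b^{(n)}$, with $b^{(n)}/n$ asymptotically arcsine distributed, and a tight family $(A_n)$ such that for all $x,y$,
$$|\rho^{(n)}(x,y)|\le A_n\exp\big(-|x-b^{(n)}|^{1/5}-|y-b^{(n)}|^{1/5}\big).$$

## 3. The effective potential

For a stochastic matrix $P$, let $e_P(x,y)$ be the probability that the chain started at $x$ hits $y$ before it returns to $x$. We write $e=e_p$. The facts we need about these probabilities are collected in Lemma B.1. As a sum over paths, $e_{p_\Lambda}(x,y)$ is lower semicontinuous in $(\omega,\Lambda)$.

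### 3.1. Crossing an interval has subexponential cost

**Lemma 3.1.** Let $\mathbb Q$ be a shift-ergodic measure on $\Omega$ under which $p$ is almost surely stochastic. Then the limits $\alpha_\pm(\mathbb Q)=-\lim_n n^{-1}\log e(0,\pm n)$ exist almost surely and in $L^1$, are constant, and at least one of them vanishes. Both vanish for $\mathbb Q=\mathbb P$.

*Proof.* By Lemma B.1(a), $\log2-\log e(x,y)$ is subadditive, and it is at most $C|x-y|$. Kingman's subadditive ergodic theorem gives the limits.

Suppose that both are positive. Then $\sum_ye(0,y)<\infty$. A trajectory that never returns to $0$ leaves every finite set, so this event has probability at most $\sum_{|y|>n}e(0,y)$ for every $n$. The chain is therefore recurrent. Its invariant measure $\pi$ is unique, so $\log\pi$ has bounded stationary increments, and $n^{-1}\log\pi(n)$ has a limit $s$ as $|n|\to\infty$. Lemma B.1(c) gives $\alpha_+=0$ if $s\ge0$, and $\alpha_-=0$ if $s\le0$. This is a contradiction.

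For $\mathbb P$, reflection symmetry gives $\alpha_+=\alpha_-$. ∎

We need a version that tolerates modifications of the chain. For $|x-y|<k$, let $\underline p_k(x,y)$ be the infimum of $p_\Lambda(x,y)$ over all $\Lambda\supset[x-k,x+k]$ and all configurations that agree with $\omega$ on $[x-k,x+k]$. Put $\underline p_k(x,y)=0$ otherwise. By compactness and lower semicontinuity, $\underline p_k$ is lower semicontinuous in $\omega$ and increases to $p$.

Call a stochastic matrix $P$ on an interval *$k$-admissible* if it has the following two properties.

- $P(x,x\pm1)\ge\kappa/2$ for all neighbours.
- $P(x,\cdot)\ge\underline p_k(x,\cdot)$ for all $x$ at distance more than $k+2$ from the ends of the interval and from one further point.

The matrices $p$ and $p_\Lambda$ are $k$-admissible for every $k$.

**Lemma 3.2.** For every $\varepsilon>0$ there are $k$, $C_\varepsilon$ and a bounded function $\chi\ge0$ of finitely many coordinates, with $\mathbb E\chi\le\varepsilon$, such that for all $\omega$ and every $k$-admissible $P$,
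$$-\log e_P(x,y)\le C_\varepsilon+\sum_{u\in[x,y]}\chi(\tau^u\omega).$$

*Proof.* Let $e_k(x,y)$ be the total $\underline p_k$-weight of the paths from $x$ to $y$ that have at most $k$ steps and meet $x$ and $y$ only at their ends. It depends on finitely many coordinates and increases to $e(x,y)$. Put
$$\chi=\ell^{-1}\big(\log2-\log e_k(0,\ell)-\log e_k(\ell,0)\big).$$
For $k>\ell$ this function is bounded. By Lemma 3.1, $\mathbb E\chi\le\varepsilon$ if first $\ell$ and then $k$ are large.

Divide $[x,y]$ into blocks of length $\ell$ and apply Lemma B.1(a). On all but boundedly many blocks, $e_P\ge e_k$. The remaining blocks and the two leftover pieces are crossed by nearest-neighbour steps at bounded cost. Averaging over the $\ell$ positions of the grid gives the claim. ∎

### 3.2. Cutting the chain

Let $2\theta$ be the probability that a site is good. Fix $\varepsilon=\mu\theta^2/100$ and the corresponding $k$ and $\chi$. Choose $k_0$ such that $\chi$ and the goodness of $0$ depend only on $\omega_{[-k_0,k_0]}$.

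Let $\xi_z^+$ be the least integer $r\ge1$ such that, for all $n\ge r$, the $n$ sites following $z+k_0$ contain at least $\theta n$ good sites and satisfy $\sum\chi(\tau^u\omega)\le2\varepsilon n$. Define $\xi_z^-$ in the same way, using the $n$ sites preceding $z-k_0$. Then $\xi_z^+$ depends only on $\omega_{\ge z}$, and $\xi_z^-$ only on $\omega_{<z}$.

Put $\xi_z=\max(\xi_z^+,\xi_z^-)$. Hoeffding's inequality for finitely dependent variables gives $\mathbb P(\xi_z>r)\le Ce^{-cr}$. For $n\ge\xi_z$, admissible $P$ and $x,y\in[z-n,z+n]$,
$$N(z,z\pm n)\ge\theta n-C,\qquad 1/e_P(x,y)\le Ce^{4\varepsilon n}.\tag{3.1}$$
If $\Lambda^\circ$ contains a good site within distance $C\xi_z$ of $z$, as is the case for $\Lambda=\mathbb Z$, then (2.3) gives
$$g_\Lambda(x,y)\le C(\xi_z+|y-z|)e^{-\mu N(x,y)},\qquad\sum_y(1+|y-z|)g_\Lambda(x,y)\le C(\xi_z+|x-z|)^3.\tag{3.2}$$

For finite $\Lambda$, let $\pi_\Lambda$ be the invariant measure of $p_\Lambda$, and put $U_\Lambda=-\log\pi_\Lambda$. In class (C), extend $U_\Lambda$ to the right endpoint with increment zero. The function $U_\Lambda$ depends only on $\omega_\Lambda$, and its increments are bounded by $\log(1/\kappa)$. Write $W_\Lambda$ for its total increment across $\Lambda$.

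**Lemma 3.3 (Cutting).** Let $\Lambda$ be finite and let $\Lambda'$ be $\Lambda\cap(-\infty,z)$ or $\Lambda\cap[z,\infty)$. Then for every $\omega$,
$$\operatorname{osc}_{\Lambda'}(U_\Lambda-U_{\Lambda'})\le C\xi_z^2.$$

*Proof.* We treat the first case; the second is symmetric. Assume that $\Lambda'\ne\Lambda$ and $|\Lambda'|\ge2$, and let $z'=\max\Lambda'^\circ$. Define a stochastic matrix $P'$ on $\Lambda^\circ$ as follows.

- The rows $x<z'$ are those of $p_{\Lambda'}$.
- Row $z'$ is $\frac12(p_{\Lambda'}(z',\cdot)+\delta_{z'+1})$.
- The rows $x>z'$ are those of $p_\Lambda$, except that jumps into $\Lambda'^\circ$ other than $z'+1\to z'$ are replaced by holding.

This chain leaves and re-enters $\Lambda'^\circ$ only at $z'$. Its invariant measure on $\Lambda'^\circ$ is therefore proportional to $\pi_{\Lambda'}$, up to a factor $2$ at $z'$.

For $x\ne y$ let $n=\max(|x-z|,|y-z|)$. We claim that, for a large constant $C_1$,
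$$|p_\Lambda(x,y)-P'(x,y)|\le Ce^{-\mu\theta^2n/8}\qquad\text{if }n\ge C_1\xi_z.\tag{3.3}$$
If $x,y>z'$, the difference vanishes. If $x$ and $y$ lie on opposite sides of the cut, or if $|x-z|\le\theta n/2$, then $N(x,y)\ge\theta n/2-C$ and (2.3) applies to both terms.

In the remaining case $x,y\le z'$ and $D=|x-z|>\theta n/2$. For $C_1$ large we have $D\ge\xi_z$, and $[x,z']$ contains a good site. Thus $\ell_\Lambda(u)\le D+|u-z|$ for all $u$. By (2.3) and (3.1),
$$\operatorname{Tr}G_x^\Lambda\le CD^2,\qquad\sum_{u\ge z-R}g_\Lambda(x,u)\le CD^2e^{-\mu\theta D}.$$
Now (2.4) gives (3.3).

Pass from $p_\Lambda$ to $P'$ by changing one row at a time. Every intermediate matrix $P$ is admissible. By Lemma B.1(d), the change of row $x$ alters the logarithm of the invariant measure by a function of oscillation at most $2\log(1+A_x)$, where
$$A_x=\max_P\sum_{y\ne x}\frac{|p_\Lambda(x,y)-P'(x,y)|}{e_P(x,y)}.$$
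Since $4\varepsilon<\mu\theta^2/8$, (3.1) and (3.3) give $A_x\le e^{C\xi_z}$ for $|x-z|<C_1\xi_z$, and $A_x\le Ce^{-c|x-z|}$ otherwise. Summing $\log(1+A_x)$ over $x$ completes the proof. ∎

We call $a$ and $b$ the *cuts* of the interval $[a,b)$. A half-line has one cut.

**Proposition 3.4 (Effective potential).** There is a random function $U$ on $\mathbb Z$, with $U(0)=0$ and bounded, stationary, centred increments, such that $\pi=e^{-U}$ satisfies $\pi p\le\pi$. For every finite or half-infinite interval $I$ there is a function $U_I$, depending only on $\omega_I$, with
$$\operatorname{osc}_I(U-U_I)\le C\sum_{z\text{ a cut of }I}\xi_z^2.\tag{3.4}$$
For finite $I$ this is the function defined above.

*Proof.* Average the increments of $U_\Lambda$ over all $\Lambda=[-a,b]$ with $n<a,b\le2n$. Along a subsequence, all these averages converge weakly in $L^2(\mathbb P)$. Let the limits be the increments of $U$. Shifting $\Lambda$ by one site changes the averages by $O(1/n)$, so the increments are stationary. They are centred by reflection symmetry.

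By Mazur's lemma, $U$ is almost surely a pointwise limit of convex combinations of the functions $U_\Lambda-U_\Lambda(0)$, with $\Lambda\uparrow\mathbb Z$. For large $\Lambda$ these functions satisfy
$$\sum_xe^{U_\Lambda(y)-U_\Lambda(x)}\underline p_j(x,y)\le1$$
for fixed $y$ and $j$. By Lemma 3.3 they also satisfy (3.4) for each fixed finite $I$. Both conditions are convex, so they pass to $U$. Letting $j\to\infty$ gives $\pi p\le\pi$.

For $I=[z,\infty)$ put $U_I(y)=\limsup_{b\to\infty}(U_{[z,b)}(y)-U_{[z,b)}(z))$. For $b\le b'$, both $U$ and $U_{[z,b')}$ differ from $U_{[z,b)}$ on $[z,b)$ by functions of oscillation at most $C(\xi_z^2+\xi_b^2)$. By ergodicity, $\liminf_b\xi_b$ is almost surely a finite constant. This gives (3.4). Left half-lines are treated in the same way. ∎

### 3.3. Fluctuations of the potential

**Proposition 3.5.** For $q\ge2$ we have $\|U(n)\|_q\le C_q\sqrt n$. The limit $\sigma^2=\lim_n\mathbb EU(n)^2/n$ exists, and $U(\lfloor n\,\cdot\rfloor)/\sqrt n$ converges in law to $\sigma$ times a two-sided Brownian motion. If $\sigma>0$, then for each fixed $C_0$,
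$$\sup_a\mathbb P\big(|W_{[0,n)}-a|\le C_0n^{1/4}\big)\le Cn^{-1/10}.\tag{3.5}$$

*Proof.* By (3.4), $\|U(n)-W_{[0,n)}\|_q\le C_q$. In particular $\mathbb EW_{[0,n)}=O(1)$. Cutting at $j$ and $j+1$ shows that $W_{[0,n)}$ is within $C(\xi_j^2+\xi_{j+1}^2)$ of a variable that does not depend on $\omega_j$. Its martingale differences are therefore bounded in $L^q$, and Burkholder's inequality gives the moment bound.

Cutting $[0,n)$ into blocks of length $m$ gives
$$U(n)=\sum_{j<\lfloor n/m\rfloor}(W_j-\mathbb EW_j)+O_{L^q}(n/m+\sqrt m),\tag{3.6}$$
with independent copies $W_j$ of $W_{[0,m)}$. Hence $s(n)=\|U(n)\|_2/\sqrt n$ satisfies $|s(n)-s(m)|\le Cn^{-1/20}$ for $n^{0.6}\le m\le n^{0.9}$. It follows that $s$ converges along the sequence $\lceil2^{(4/3)^j}\rceil$, and then along all integers.

Take $m=\lfloor n^{4/5}\rfloor$ in (3.6). Lyapunov's central limit theorem gives convergence of the finite-dimensional distributions, and the fourth moment bound gives tightness.

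For (3.5), use the same blocks together with the Berry–Esseen theorem, whose error is $O(n^{-1/10})$. The incomplete last block is independent of the others and can be conditioned on. The sum of the cutting errors is $O_{L^q}(n^{1/5})$, so it exceeds $n^{1/4}$ with probability $O(1/n)$. ∎

**Proposition 3.6.** If there is a ratchet, then $\sigma>0$.

*Proof.* Let $\varpi$ be a ratchet with $v>0$; the other sign is symmetric. Put $B=[-M,M]$ and $\Lambda=[-\beta M,\beta M)$, where $\beta$ is a large constant. Let $E$ be the event that $\omega$ is within $\eta$ of $\varpi$ at every site of $B$. It has positive probability. For small $\eta$, the good sites of $\varpi$ in the interior of $B$ are also good for $\omega\in E$. We show that $W_\Lambda$ is strongly negative on $E$.

*Step 1: the centre of $B$ carries little mass.* Solving the Poisson equation on one period gives a function $\zeta$, with $\zeta(x)-x$ periodic, such that $\sum_yp^\varpi(x,y)(\zeta(y)-\zeta(x))=v$. Let $f(s)=\tanh(\lambda s)$ and $F=f\circ\zeta$. Since $|f''|\le2\lambda f'$,
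$$|f(s+h)-f(s)-hf'(s)|\le\lambda h^2e^{2\lambda|h|}f'(s).$$

Let $\omega\in E$ and $|x|\le M/2$. By (2.3), $p_\Lambda(x,y)\le Ce^{-c|x-y|}$ for $y\in B$, and a jump out of $B$ has probability at most $Ce^{-cM}$. Since $p^\varpi$ is stochastic, lower semicontinuity shows that $p_\Lambda(x,\cdot)$ is uniformly close to $p^\varpi(x,\cdot)$ in $\ell^1$ when $\eta$ is small and $M$ is large. Fixing $\lambda$ small, we obtain
$$\sum_yp_\Lambda(x,y)(F(y)-F(x))\ge\tfrac v2f'(\zeta(x))-Ce^{-cM}.$$

For $|x|>M/2$ the left side has absolute value at most $Ce^{-cM}$. Indeed, $F$ is exponentially close to a constant beyond each of the points $\pm M/4$, and a jump past that point has probability at most $Ce^{-cM}$.

Summed against $\pi_\Lambda$, the left side vanishes. Hence, with $c_1>0$ independent of $\eta$ and $\beta$,
$$\pi_\Lambda(0)\le C|\Lambda|e^{-c_1M}\max\pi_\Lambda.\tag{3.7}$$

*Step 2: moving right is cheap.* Let $\Xi$ be the maximum of $-\log e_{p_\Lambda}(x,y)$ over $x<y$ in $\Lambda^\circ$. The chain of $\varpi$ is transient to the right, so $\sum_{y>0}e^\varpi(0,y)=\infty$. Hence $\alpha_+=0$ for the invariant measure on the orbit of $\varpi$.

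Given $\varepsilon'>0$, there is therefore a multiple $\ell$ of the period with $e^\varpi(0,\ell)>2e^{-\varepsilon'\ell}$. For small $\eta$, lower semicontinuity gives the same bound on $E$ for all but boundedly many of the blocks $[j\ell,(j+1)\ell]$ in $B$. Outside $B$ we use Lemma 3.2 with $\varepsilon'$. By Lemma B.1(a),
$$\mathbb E[\Xi\mid\omega_B]\le4\beta M\varepsilon'+C_{\varepsilon'}\qquad\text{on }E.$$

Let $a$ and $b$ be the endpoints of $\Lambda^\circ$. Lemma B.1(b) gives $\pi_\Lambda(a)\le e^\Xi\pi_\Lambda(0)$ and $\max\pi_\Lambda\le e^\Xi\pi_\Lambda(b)$. With (3.7), this yields $W_\Lambda\le-c_1M+2\Xi+\log(C|\Lambda|)$. Choosing $\varepsilon'$ small, then $\eta$ small and $M$ large, we get
$$\mathbb E[W_\Lambda\mid\omega_B]\le-c_1M/2\qquad\text{on }E.$$

*Step 3: the variance.* The sums that define $\xi_{\pm\beta M}$ involve $\omega_B$ only for $n\ge(\beta-2)M$, and then $\omega_B$ changes them by at most $CM$. If $\beta$ is large, $\xi_{\pm\beta M}$ therefore have exponential tails conditionally on $\omega_B$, uniformly in $M$ and $\omega_B$.

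Apply (3.4) to $\Lambda$ and to the two half-lines outside it. The half-line terms are independent of $\omega_B$ and have bounded mean. For $M$ large and fixed, it follows that
$$\mathbb E[U(y)-U(x)\mid\omega_B]\le-1\qquad\text{on }E,$$
whenever $x<-\beta M$ and $y\geq\beta M$. This conditional expectation is centred, so its variance is at least $\mathbb P(E)$.

Finally, $\operatorname{Var}U(n)\ge\sum_j\operatorname{Var}\mathbb E[U(n)\mid\omega_{B_j}]$ for disjoint translates $B_j$ of $B$. A number of translates proportional to $n$ fit into $[0,n]$ at the required distance from its ends. Hence $\sigma>0$. ∎

## 4. Proof of the criterion

From now on $\sigma>0$. By Skorokhod's theorem we may couple the disorder, for each $n$, to a two-sided Brownian motion $w$ of variance $\sigma^2$, so that $U(\lfloor n\,\cdot\rfloor)/\sqrt n\to w$ locally uniformly in probability.

### 4.1. Minima of the potential are sharp

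Let $\mathcal A^+(z,h,n)$ be the event that $\xi_z^+\le\sqrt h$ and that $U_{[z,\infty)}\ge U_{[z,\infty)}(z)-h$ on $[z,z+n]$. Define $\mathcal A^-(z,h,n)$ analogously on $(-\infty,z)$. These events depend on $\omega_{\ge z}$ and on $\omega_{<z}$, respectively. The following lemma bounds a persistence probability by an expected maximum, an idea taken from [AGP].

**Lemma 4.1.** For large $h$, $\mathbb P(\mathcal A^\pm(z,h,n))\le Ch/\sqrt n$.

*Proof.* We treat $\mathcal A^+$. Let $m=\lceil h^2\rceil$ and $z=m$, and assume $n\ge m$. Consider the event that $\xi_m^-\le\sqrt h$ and that $U_{(-\infty,m)}$ rises by at least $C_2h$ between $0$ and $m-1$. It is independent of $\mathcal A^+$, and by Proposition 3.5 its probability is at least $c$. If both events occur and $C_2$ is large, then (3.4) gives $U\ge h$ on $[m,m+n]$. With $k=\lfloor n/m\rfloor$, we obtain
$$c\,\mathbb P(\mathcal A^+)\le\mathbb P\big(U(jm)\ge h\text{ for }1\le j\le k\big)=:P_k.$$
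Consider the translates of the last event by $0,m,\dots,(k-1)m$. If $j$ of them occur, then $\operatorname{osc}_{[0,2n]}U\ge jh$. By stationarity and the moment bound, $khP_k\le\mathbb E\operatorname{osc}_{[0,2n]}U\le C\sqrt n$. ∎

Call $b$ an *$n$-minimum* if $U(b)\le U(y)$ for all $|y-b|\le n$.

**Lemma 4.2.** For all $\beta,\epsilon>0$ there is $r_0$ such that, for large $n$ and with probability at least $1-\epsilon$, every $n$-minimum $b\in[-\beta n,\beta n]$ satisfies
$$\xi_b\le r_0,\qquad U(y)-U(b)\ge\tfrac12|y-b|^{1/4}\quad\text{for }r_0\le|y-b|\le n/100.$$

*Proof.* Let $r$ be a power of $2$. We use two properties of a site $b$.

- It is *$r$-tame* if on $[b-3r,b+3r]$ we have $\xi_z\le r^{1/10}$ and $\operatorname{osc}U\le r^{0.51}$.
- It is *$r$-isolated* if $U(y)-U(b)\ge r^{1/4}$ for $r\le|y-b|\le2r$.

By the moment bounds, with probability tending to one all $|b|\le\beta n$ are $r$-tame for all $r\in[\sqrt n,n]$. It suffices to show that every $n$-minimum has both properties for all $r\in[r_0/2,n/100]$. If one of them fails, take the largest such $r$. Then $b$ is $4r$-tame.

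Suppose that this happens for some $b\in[0,r)$. Put $I=[-5r,5r)$ and $h=4r^{0.51}$. The errors in (3.4) at the cuts $\pm5r$ are at most $Cr^{1/5}$. Since $b$ is an $n$-minimum, both $\mathcal A^+(5r,h,n/2)$ and $\mathcal A^-(-5r,h,n/2)$ occur. So does one of the following events, which depend only on $\omega_I$.

1. For some $z\in[-3r,4r]$, an inequality in the definition of $\xi_z^\pm$ fails at a length between $r^{1/10}-1$ and $(4r)^{1/10}$.
2. We have $\operatorname{osc}U_I>r^{0.51}/2$.
3. The function $U_I$ is within $2r^{1/4}$ of its minimum at two points at distance at least $r$.

The first two events have probability $O(1/r)$. In the third, one of the twenty intervals $I'=[jr/2,(j+1)r/2)$ in $I$ separates the two points. Apply (3.4) to $I'$ and to the two parts of $I\setminus I'$. Outside an event of probability $O(1/r)$, this confines $W_{I'}$ to an interval of length $Cr^{1/4}$ determined by $\omega_{I\setminus I'}$. By (3.5), the third event has probability at most $Cr^{-1/10}$.

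By independence and Lemma 4.1, the total probability is at most $C(h^2/n)r^{-1/10}=Cr^{0.92}/n$. Summing over the $O(n/r)$ translates of $[0,r)$ and over $r\ge r_0/2$ gives $Cr_0^{-0.08}$. ∎

We use the lemma as follows. Suppose that $I/n$ converges to a compact interval on which $w$ has a unique minimizer, located in the interior. Let $b$ minimize $U$ on $I$. With probability close to one, $b$ is a $\delta n$-minimum for some small $\delta$, and $U-U(b)$ is of order $\sqrt n$ on the part of $I$ at distance at least $\delta n/100$ from $b$. Hence, with probability as close to one as we wish if $r_0$ and $n$ are large,
$$\xi_b\le r_0,\qquad U(y)-U(b)\ge\tfrac12|y-b|^{1/4}-r_0\quad\text{for all }y\in I.\tag{4.1}$$

### 4.2. Steady states

*Proof of Theorem 2.5(3).* With probability tending to one, $\Lambda=[1,n]$ contains a good site. Then $\mathcal L^0_\Lambda$ is invertible, and $\mathcal L_\Lambda(\rho)=0$ is equivalent to $\rho=\sum_x\langle\psi_x,\rho\psi_x\rangle G^\Lambda_x$. The coefficients must form an invariant measure of $p_\Lambda$. So the steady state is unique and proportional to $\sum_x\pi_\Lambda(x)G_x^\Lambda$.

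Let $b=b^{(n)}$ minimize $U$ on $\Lambda$. Then $b/n$ is asymptotically arcsine distributed. The oscillation of $U-U_\Lambda$ is tight by (3.4), and $\operatorname{Tr}G_b^\Lambda\ge c$. By (4.1) and (3.2), there is a tight prefactor $A$ with
$$\rho^{(n)}(y,y)\le A\sum_xe^{-|x-b|^{1/4}/2}(1+|y-b|)e^{-\mu N(x,y)}.$$
Now $N(x,y)\ge\theta|y-b|-|x-b|-C(r_0)$. Splitting the sum at $|x-b|=\theta|y-b|/2$ gives $\rho^{(n)}(y,y)\le A'e^{-c|y-b|^{1/4}}$, with $A'$ tight. Positivity gives $|\rho^{(n)}(x,y)|^2\le\rho^{(n)}(x,x)\rho^{(n)}(y,y)$, which completes the proof. ∎

### 4.3. Dynamics

Let $\Phi(z)$ be the total $\pi$-flux of the jumps that start on one side of $z$ and land at $z$ or on the other side. By (2.3), Lemma B.1(b) and (3.1),
$$\Phi(z)\le C\sum_x\pi(x)e^{-\mu N(x,z)}\le\pi(z)e^{C\xi_z}.\tag{4.2}$$
The chain started at $x$ makes such a jump within $T$ steps with probability at most $T\Phi(z)/\pi(x)$. It does so within one excursion from $x$ with probability at most $\Phi(z)/\pi(x)$.

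With probability tending to one, $\xi_z\le(\log n)^2$ for all $|z|\le n^2$, and $U$ exceeds $n^{1/3}$ somewhere in each of $[-n,0]$ and $[0,n]$. The probability of never returning to $0$ is therefore zero. So the chain is almost surely recurrent, and $\pi$ is its invariant measure.

*Proof of Theorem 2.5(2).* Put $n=(\log t)^2$. We use the following known facts [NP, Ke]. The extrema of $w$ of depth at least $1$ form a discrete alternating sequence. Let $a_-<0<a_+$ be the two maxima in this sequence next to the origin, and let $b_*$ be the minimum between them. Then $\sigma^2b_*$ has Kesten's distribution.

Assume $b_*>0$; the other case is symmetric. Almost surely there is $\eta>0$ such that:

- **(a)** $b_*$ is the unique minimizer of $w$ on $[a_-,a_+]$, and $w(a_\pm)>w(b_*)+1+\eta$;
- **(b)** $w(a_-)>\max_{[0,b_*]}w+\eta$;
- **(c)** $w(y)-w(x)<1-\eta$ whenever $x\in[a_-,a_+]$ and $y$ lies between $x$ and $b_*$.

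Let $z_\pm=\lfloor a_\pm n\rfloor$ and $I=(z_-,z_+)$, and let $b$ minimize $U$ on $I$. Then $b/n\to b_*$. The time and place of the first jump are tight, so we may condition on $Y_0=x_0$, with $x_0$ bounded, and on $s_0\le t/4$. The limits below hold in probability.

*Step 1: the chain stays in $I$.* By (4.2), Lemma B.1(c) and (b), the probability of leaving $I$ to the left before hitting $b$ is at most
$$\frac{\Phi(z_-)}{\pi(x_0)e(x_0,b)}\le Cn\exp\Big(\max_{[x_0,b]}U-U(z_-)+C(\log n)^2\Big)\to0.$$
Let $T=t^{1+\eta/4}$ and $I_b=[b,b+n^{0.6}]$. By (2.3), the probability of jumping over $I_b$ within $T$ steps is at most $CTe^{-cn^{0.6}}\to0$. For $x\in I_b$ we have $U(x)=U(b)+o(\log t)$. By (a), the probability of leaving $I$ from such an $x$ within $T$ steps is at most
$$T\big(\Phi(z_-)+\Phi(z_+)\big)/\pi(x)\to0.$$
The expected number of jumps up to time $t$ is at most $Ct$. So, with probability tending to one, all jumps up to time $t$ land in $I$. The same holds for the process started at $b$.

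*Step 2: the chain reaches $b$.* By Lemma B.1 and (c), the expected number of visits to $x\in I$ before hitting $b$ is at most
$$1/e(x,b)\le Cn\exp\Big(\max_{[x,b]}U-U(x)\Big)\le t^{1-\eta/2}.$$
Each visit lasts $\operatorname{Tr}G_x\le C(\log n)^6$ on average, by (3.2). Together with Step 1, this shows that a jump to $b$ occurs before time $t/2$ with probability tending to one. Up to a remainder of vanishing trace, $\rho_t$ is therefore a mixture of the states $e^{s\mathcal L}(\Pi_b)$ with $t/2\le s\le t$.

*Step 3: the state stays close to $b$.* We adapt Golosov's comparison with the invariant measure [Go]. Start from $\Pi_b$. The jumps to $b$ form a renewal process with at most $C$ expected renewals in any unit time interval. Each cycle contains on average $\pi(x)/\pi(b)$ jumps to $x$. So the expected number of jumps to $x$ in any unit time interval is at most $C\pi(x)/\pi(b)$. By (2.2) and Step 1,
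$$\int_{s-1}^se^{s'\mathcal L}(\Pi_b)\,ds'\le C\sum_{x\in I}\frac{\pi(x)}{\pi(b)}G_x+(\text{a positive operator of trace }o(1)),$$
uniformly in $s\in[t/2,t]$.

Let $F=\min(1,|X-b|/r)$. By (2.1), $\|\mathcal L^*(F)\|\le C/r$, so the time average can be removed at the cost $C/r$. With (3.2) we get
$$\operatorname{Tr}F\rho_t\le o(1)+\frac Cr\sum_{x\in I}e^{U(b)-U(x)}(\xi_b+|x-b|)^3.$$
The sum is tight by (4.1). Thus the position is within a tight distance of $b$, and so is its median $b_t$. Since $b/n\to b_*$, both assertions follow. ∎

*Proof of Theorem 2.5(1).* The lower bound follows from part (2). For the upper bound let $n=(\log t)^2\ge1$, let $u$ be large, and put $D=\lceil un\rceil$ and $m=\lceil\sqrt u\,n\rceil$. Consider the event on which:

- $\xi_z\le m^{1/10}$ for all $|z|\le3D$;
- for some $z\in[D/2,D-m]$ we have $U(z+m)-U(y)\ge\sqrt m$ for all $y\in[z,z+m^{0.6}]$;
- the mirror image of the last condition holds on the left.

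The interval $[D/2,D]$ contains of order $\sqrt u$ disjoint blocks of length $m$. By Proposition 3.5, the finite-volume potential of each block shows such a rise, with $2\sqrt m$ in place of $\sqrt m$, independently and with probability at least $c$. By (3.4), our event therefore fails with probability at most $C_qu^{-q}$ for every $q$.

On this event, argue as in Step 1 with $T=e^{\sqrt m/2}$. The chain is unlikely to jump over $[z,z+m^{0.6}]$, and from there it is unlikely to cross $z+m$. We find that a jump lands outside $[-D,D]$ before time $t$ with probability at most $Cte^{-\sqrt m/4}$. The expected number of such jumps is then at most $Ct^2e^{-\sqrt m/4}$. For $y$ within distance $R$ of $\pm2D$, (2.2) and (3.2) give
$$\int_0^t\rho_s(y,y)\,ds\le Cm^{1/10}\big(te^{-cD}+t^2e^{-\sqrt m/4}\big)\le Ce^{-u^{1/4}/8}.$$
By (2.1), the same bound holds for $\sup_{s\le t}\operatorname{Tr}1_{|X|>2D}\rho_s$. Integrating over $u$ yields
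$$\mathbb E\sup_{s\le t}\operatorname{Tr}|X|^q\rho_s\le C(\log t)^{2q}.$$
The almost sure bound follows from the Borel–Cantelli lemma along $t=\exp(2^j)$. ∎

## 5. Applications

### 5.1. The Anderson model with coherence creation

**Theorem 5.1.** In Example 2.2, let $J\ne0$, $\gamma>0$ and $\gamma_0\ge0$, and let the support $S$ be infinite. Then there is a ratchet of period three, and all conclusions of Theorem 2.5 hold.

This covers every compactly supported single-site density, at every non-zero disorder strength.

*Proof.* Let $v(a,b,c)$ be the drift for the periodic potential $(a,b,c)$, defined for all non-constant real triples.

*Analyticity.* The generator $\mathcal L^0$ is affine in the triple and invertible by Lemma 2.3. So $G_x=-(\mathcal L^0)^{-1}(\Pi_x)$ is real analytic with values in the trace class. The transition probabilities between residue classes and the mean displacements (2.5) are traces of $G_x$ against fixed bounded operators. Hence $v$ is real analytic.

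*Non-vanishing.* Take the potential $(0,\lambda,2\lambda)$ with $\lambda\to\infty$. Normalize $\Theta$ so that the entries $m_x=\Theta(x,x)$ sum to one over a period. By positivity, all entries of $\Theta$ are bounded by $1$. The equation $\mathcal L(\Theta)=0$ then gives $\Theta(x,y)=O(1/\lambda)$ for $|x-y|\in\{1,2\}$. Its $(x,x+1)$ entry reads
$$i(\varpi_x-\varpi_{x+1})\Theta(x,x+1)=2\gamma(m_x+m_{x+1})+iJ(m_{x+1}-m_x)+O(1/\lambda).$$
A direct computation of $\mathcal L^*(1_{X>x})$ shows that the current is
$$j=\gamma(m_x-m_{x+1})-2J\operatorname{Im}\Theta(x,x+1).\tag{5.1}$$
Therefore
$$j=\gamma(m_x-m_{x+1})+\frac{4\gamma J(m_x+m_{x+1})}{\varpi_x-\varpi_{x+1}}+O(\lambda^{-2}).$$
Summing over a period gives $j=O(1/\lambda)$, and hence $m_x=\frac13+O(1/\lambda)$. Summing once more,
$$3j=\frac{8\gamma J}{3\lambda}\Big(-1-1+\frac12\Big)+O(\lambda^{-2})=-\frac{4\gamma J}\lambda+O(\lambda^{-2}).$$
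By (2.5), $v(0,\lambda,2\lambda)\ne0$ for large $\lambda$.

*Conclusion.* Suppose that $v$ vanishes on all non-constant triples in $S^3$. The set $S$ has an accumulation point, so we can apply the identity theorem in one variable at a time. First, $v(a,b,c)=0$ for $a\ne b$ in $S$ and all real $c$. Next, it vanishes for $b\in S$, $c\ne b$ and all real $a$. Finally, it vanishes for all real $b$ and all $a\ne c$. This contradicts the previous step. ∎

Coherent hopping is essential here. For $J=0$, formula (5.1) shows that the diagonal evolves as a simple random walk, whatever the potential.

### 5.2. The dichotomy in the presence of dephasing

**Theorem 5.2.** Let $\mathcal L$ be of class (D). If it has a ratchet, the conclusions of Theorem 2.5 hold. If it has none, there is a non-random $\mathsf D>0$ such that, almost surely and for every finitely supported initial state, the distribution of $X/\sqrt t$ in $\rho_t$ converges weakly to the centred Gaussian law of variance $\mathsf D$.

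*Proof.* Assume that there is no ratchet. All sites are good, so $p$ is stochastic with uniformly exponential tails for every $\omega$.

*Step 1: $\alpha_\pm(\mathbb Q)=0$ for every shift-ergodic $\mathbb Q$.* Suppose that $\alpha=\alpha_-(\mathbb Q)>0$; the other case is symmetric. Then $\alpha_+(\mathbb Q)=0$ by Lemma 3.1.

Fix $\epsilon>0$, let $n$ be large, and put $x=\lfloor3n/4\rfloor$ and $y=\lfloor n/4\rfloor$. Let $\varpi$ be the periodic extension of $\omega_{[0,n)}$. The proof of Lemma 3.2, restricted to rightward crossings, applies under $\mathbb Q$. By the ergodic theorems we can therefore choose $\omega$ such that:

- $e^\omega(u,u')\ge e^{-2\epsilon n}$ for $0\le u<u'<n$;
- $e^\varpi(u,u')\ge e^{-2\epsilon n}$ for $0<u'-u\le n$;
- $e^\omega(x,y')\le e^{-\alpha(x-y')/2}$ for all $y'\le y$.

The chain of $\varpi$ has zero drift and is therefore recurrent. By Lemma B.1, its periodic invariant measure varies by at most a factor $e^{2\epsilon n}$, and $e^\varpi(x,y)\ge e^{-4\epsilon n}$.

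For $u\ge x$, let $h(u)$ be the probability, starting from $u$, of entering $(-\infty,y]$ before returning to $[x,\infty)$. Decompose an excursion from $x$ at its last visit to $[x,\infty)$ before it first enters $(-\infty,y]$. This gives
$$e^\varpi(x,y)\le e^{2\epsilon n}\sum_{u\ge x}h^\varpi(u).$$
By (2.3), the terms with $u>7n/8$ sum to at most $Ce^{-\mu n/8}$.

For the other terms, couple the chains of $\varpi$ and $\omega$. By (2.4) with $\Lambda'=[0,n)$, their rows in $[y,7n/8]$ differ by at most $Ce^{-\mu n/16}$ in $\ell^1$. By Lemma B.1(b), the chain of $\varpi$ makes on average at most $ne^{2\epsilon n}$ steps in $(y,x)$ before hitting $x$. By Lemma B.1(a),
$$h^\omega(u)\le\sum_{y'\le y}e^\omega(u,y')\le2e^{2\epsilon n}\sum_{y'\le y}e^\omega(x,y')\le Ce^{2\epsilon n-\alpha n/4}.$$
Altogether $e^{-4\epsilon n}\le Cn^2e^{4\epsilon n}(e^{-\alpha n/4}+e^{-\mu n/16})$. This is false for small $\epsilon$ and large $n$.

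*Step 2: the potential is bounded.* We use the semi-uniform ergodic theorem [Mo, Theorem A.3]. It states that for a subadditive sequence of upper semicontinuous functions $f_n$ over a continuous map of a compact metric space,
$$\lim_n n^{-1}\sup f_n=\sup_{\mathbb Q\text{ ergodic}}\lim_n n^{-1}\int f_n\,d\mathbb Q .$$
By Step 1, $\sup_\omega(-\log e(0,\pm n))=o(n)$. The functions $e_k$ in Lemma 3.2 are lower semicontinuous and increase to $e$. By compactness, for every $\varepsilon$ we may therefore take $\chi\le\varepsilon$ everywhere. Then $\xi_z=1$ for all $z$ and $\omega$, and the errors in Lemma 3.3 are uniformly bounded.

Repeat a finite configuration $\omega_\Lambda$ periodically $j$ times. By Lemma 3.3, the total increment of the potential is $jW_\Lambda+O(j)$, with a constant independent of $\Lambda$ and $\omega$. By Lemmas 3.2 and B.1(b), it is also $o(j)$. Hence $|W_\Lambda|\le C$. Applying this to subintervals gives $\operatorname{osc}U_\Lambda\le C$ for all $\omega$ and $\Lambda$.

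*Step 3: a harmonic coordinate.* Normalize $\pi_\Lambda$ to have average one, and take a weak limit of averages over $\Lambda$ as in Proposition 3.4. This gives a stationary function $\pi$ with $c\le\pi\le C$. The kernels $p_\Lambda$ converge to $p$ with uniform exponential tails. So $\pi$ is invariant and has zero net flux across every bond. Define
$$A(z,z')=\sum_{x>z}\pi(x)\,[(1-p)1_{>z'}](x).$$
For $z'\le z$, this is the flux from $(z,\infty)$ to $(-\infty,z']$. For $z'>z$, the absence of net flux makes it equal to the flux from $(-\infty,z]$ to $(z',\infty)$. Thus $|A(z,z')|\le Ce^{-\mu|z-z'|}$.

If $f$ is real and has a finitely supported gradient, the absence of net flux also gives
$$\langle\nabla f,A\nabla f\rangle=\tfrac12\sum_{x,y}\pi(x)p(x,y)(f(x)-f(y))^2\ge c\|\nabla f\|^2.$$
This lower bound survives conjugation of $A$ by $e^{\pm\lambda X}$ for small $\lambda$. As in the Combes–Thomas argument, the entries of $A^{-1}$ therefore decay exponentially. So $\phi=A^{-1}\mathbf 1$ is a bounded stationary function with $A\phi=\mathbf 1$.

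Apply the lower bound to $\phi1_{[-n,n]}$ and use the ergodic theorem. This gives $\mathbb E\phi(0)\ge c\,\mathbb E\phi(0)^2>0$. Let $h(x+1)-h(x)=\phi(x)$. Then $h(x)/x\to\mathbb E\phi(0)$, and
$$\pi(x)[(1-p)h](x)=(A\phi)(x-1)-(A\phi)(x)=0.$$

Thus $h(Y_k)$ is a martingale whose increments have uniform exponential tails. The environment seen from $Y_k$ is stationary and ergodic under the measure proportional to $\pi(0)\mathbb P$, by Kozlov's standard argument [Ko]. The martingale invariance principle now holds for almost every $\omega$, with positive non-random variance, and it carries over to $Y_k$.

The times $s_k$ form a Poisson process of rate $\gamma_0$. In (2.2), the time since the last jump is therefore tight. By (2.1), so is the distance of the position from the last jump. This proves the theorem. ∎

If all jump operators are normal, $\Theta$ is a multiple of the identity and carries no current. This is why dephasing alone produces diffusion. The diffusive alternative is nevertheless unstable.

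**Proposition 5.3.** Let $\mathcal L$ be of class (D), and let $a,b,c\in S$ be distinct. Choose a continuous $r>0$ on $S^2$ with
$$r(a,b)r(b,c)r(c,a)\ne r(b,a)r(c,b)r(a,c).$$
Add the jump operators $\sqrt{s\,r(\omega_x,\omega_y)}\,|\delta_y\rangle\langle\delta_x|$ for all neighbours $x,y$. Then the conclusions of Theorem 2.5 hold for all sufficiently small $s>0$.

*Proof.* The new Lindbladian is of class (D). As in Theorem 5.1, the drift of the periodic configuration $(a,b,c)$ is real analytic in $s\in[0,\infty)$. Let $s\to\infty$ in the equation for the normalized $\Theta$. Its off-diagonal entries tend to zero, and its diagonal tends to the stationary measure of the classical periodic walk with rates $r$. The current divided by $s$ tends to the current of that walk, which is non-zero by the choice of $r$. So the zeros of the drift are isolated in $[0,\infty)$. ∎

## 6. Concluding remarks

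The localization proved here differs from Anderson localization in one respect. The width of the position distribution stays tight, but its centre continues to move, on the scale $(\log t)^2$. Theorem 2.5 also complements the decay of off-diagonal elements in [KW]: in one dimension, the whole steady state decays away from a single point of the diagonal.

The role of periodic configurations in Theorem 5.2 is analogous to that of periodic orbits in Livšic's theorem on coboundaries [Li]. The exponent $1/5$ in Theorem 2.5(3) is not optimized.

Our arguments are one-dimensional, and they say nothing about the expected diffusion in dimensions $d\ge2$. For single-site distributions with finite support the criterion remains valid, but we have not verified it for Example 2.2.

## Appendix A. Absorption estimates

*Proof of Lemma 2.3.* Let $\rho$ be a state, let $0<\epsilon\le1$, and put $G=(\epsilon-\mathcal L^0_\Lambda)^{-1}(\rho)\ge0$. Write $g(y)=G(y,y)$ and $p(y)=\langle\psi_y,G\psi_y\rangle$, so that $\sum_yp(y)\le1$. We prove bounds that are uniform in $\epsilon$ and then let $\epsilon\downarrow0$.

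We first show that, for every good $z\in\Lambda^\circ$ and every $y\in\Lambda$,
$$g(y)\le C(1+|y-z|)\sum_{\operatorname{dist}(u,[y,z])\le1}p(u)+C\operatorname{Tr}1_{\{z,z+1\}}\rho.\tag{A.1}$$
In class (D) this is trivial, because $g=p/\gamma_0$.

In class (C) put $d_u=\delta_u-\delta_{u+1}$, so that $p(u)=2\gamma\langle d_u,Gd_u\rangle$. We have $K_\Lambda G+GK_\Lambda^*=\epsilon G-\rho$. Up to bounded linear combinations of $d_{z-1},d_z,d_{z+1}$,
$$K_\Lambda^*d_z\equiv i(\omega_z-\omega_{z+1})\delta_z,\qquad K_\Lambda^*\delta_z\equiv i\omega_z\delta_z.$$
Take the matrix element of the equation between $d_z$ and $\delta_z$, and apply the Cauchy–Schwarz inequality for the form $G$. With $Q=p(z-1)+p(z)+p(z+1)$, we get
$$\eta_0\,g(z)\le C\sqrt{Q\,g(z)}+CQ+C\operatorname{Tr}1_{\{z,z+1\}}\rho.$$
This gives (A.1) for $y=z$. The general case follows from $|\sqrt{g(u+1)}-\sqrt{g(u)}|\le C\sqrt{p(u)}$.

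Now let $\rho$ be supported near $x$, and put $T(z)=\sum_{y>z}p(y)$. Take the trace of $(\epsilon-\mathcal L^0_\Lambda)(G)=\rho$ against $1_{X>z}$. For $z$ to the right of the support of $\rho$, (2.1) gives
$$T(z)\le\operatorname{Tr}\mathcal L_\Lambda^*(1_{X>z})G\le C\sum_{|y-z|\le R}g(y).$$
If $z$ is good, (A.1) bounds the right side by $C(T(z-r)-T(z+r))$, where $r=R+2$. Since $T$ is non-increasing,
$$T(z+r)\le\frac C{C+1}\,T(z-r).$$
Iterating over good sites with disjoint windows gives the first bound in (2.3) on the right of $x$. The left side is symmetric. The second bound follows from the first and from (A.1), with $z$ the good site nearest to $y$.

If $\ell_\Lambda$ is bounded, summing (A.1) over $y$ gives $\int_0^\infty\operatorname{Tr}e^{t\mathcal L^0_\Lambda}(\rho)\,dt\le C$ for all states. The integrand is non-increasing, so the norm of the semigroup is $O(1/t)$. It therefore decays exponentially.

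For (2.4), define $G'$ like $G$ but with $\Lambda'$ in place of $\Lambda$. Then
$$G-G'=(\epsilon-\mathcal L^0_{\Lambda'})^{-1}(M),\qquad M=(\mathcal L^0_\Lambda-\mathcal L^0_{\Lambda'})(G).$$
Splitting $M$ into its positive and negative parts gives
$$\sum_{y\in\Lambda'^\circ}|\langle\psi_y,(G-G')\psi_y\rangle|\le\|M\|_1.$$
All terms of $\mathcal L^0_\Lambda-\mathcal L^0_{\Lambda'}$ are supported in the set $E$ of sites within distance $R$ of $\Lambda\setminus\Lambda'$. Hence $\|M\|_1\le C(\operatorname{Tr}G\cdot\operatorname{Tr}1_EG)^{1/2}$. ∎

## Appendix B. Escape probabilities

The following facts are elementary. Part (d) is in the spirit of the entrywise perturbation bounds of [OC].

**Lemma B.1.** Let $P$ be a stochastic matrix on an interval, with $P(x,x\pm1)\ge\kappa$, and let $e=e_P$.

**(a)** For distinct $x,y,z$ we have $e(x,z)\ge\frac12e(x,y)e(y,z)$.

**(b)** From any starting point, the expected number of visits to $x$ before hitting $y$ is at most $1/e(x,y)$. Let $\pi>0$ satisfy $\pi P\le\pi$. Then $P^k(x,y)$ and the expected number of visits to $y$ in an excursion from $x$ are both at most $\pi(y)/\pi(x)$. In particular, $\pi(y)\ge\pi(x)e(x,y)$.

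**(c)** If $P$ is recurrent, such a $\pi$ is invariant and unique up to a factor, and the expected number of visits in an excursion equals $\pi(y)/\pi(x)$. Moreover, $\pi(x)e(x,y)$ is symmetric in $x,y$, and
$$\frac1{e(x,y)}\le\frac1\kappa\sum_{u\in[x,y]}\frac{\pi(x)}{\pi(u)}.$$

**(d)** Let $P$ and $P'$ be two such matrices on a finite interval that differ only in row $x$, with invariant measures $\pi$ and $\pi'$. Put $A=\sum_{y\ne x}|P(x,y)-P'(x,y)|/e_P(x,y)$, and define $A'$ with $e_{P'}$ in place of $e_P$. Then
$$\operatorname{osc}(\log\pi-\log\pi')\le\log(1+A)+\log(1+A').$$

*Proof.* Let $T_u$ be the hitting time of $u$. The strong Markov property and the decomposition into excursions from $x$ give
$$e(x,z)\ge e(x,y)\,\mathbf P_y(T_z<T_x),\qquad e(x,z)\ge e(x,y)\,\mathbf P_x(T_z<T_y),$$
$$e(y,z)\le\mathbf P_y(T_z<T_x)+\mathbf P_x(T_z<T_y).$$
These imply (a).

Part (b) and the first assertions of (c) are standard. For the rest of (c), observe the chain only on $[x,y]$. This preserves $\pi$ and $e$. For a finite irreducible chain, $1/(\pi(x)e(x,y))$ is a constant multiple of the commute time between $x$ and $y$ [AF, Corollary 2.8]. It is therefore symmetric and satisfies the triangle inequality. Apply this inequality along nearest-neighbour steps.

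For (d), let $a(y,u)$ be the expected number of visits to $u$ before hitting $x$, starting from $y$. It is the same for both chains. For $u\ne x$,
$$\frac{\pi(u)}{\pi(x)}=\sum_{y\ne x}P(x,y)a(y,u),\qquad\frac{\pi(u)}{\pi(x)}\ge e_P(x,y)a(y,u).$$
Hence $\pi'(u)/\pi'(x)\le(1+A)\pi(u)/\pi(x)$. Exchanging $P$ and $P'$ gives the opposite bound. ∎
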